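\documentclass[preprint,12pt]{elsarticle}
\usepackage{amsfonts,amssymb,amsmath,amsthm,mathrsfs}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\T{\mathbb{T}}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\C{\mathbb{C}}
\def\cH{\mathcal{H}}
\def\cK{\mathcal{K}}
\def\cI{\mathcal{I}}
\def\cU{\mathcal{U}}
\def\F{\mathscr{F}}
\def\one{\mathbf{1}}
\def\HS{\mathrm{HS}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\spec}{spec}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Dom}{Dom}
\DeclareMathOperator{\ad}{ad}

\begin{document}

\begin{frontmatter}

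\title{Floquet expansions and global hypoellipticity for time-periodic Schr\"odinger operators on surfaces and on $\R^n$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the operators $L_\omega=\omega D_t+P+V(t)$, where $P$ is positive with eigenvalues growing at least linearly, and $V$ is any smooth periodic family of bounded self-adjoint operators. No commutation, smallness, spectral gap or integrability is assumed. For almost every $\omega$ we construct a basis of Floquet modes which characterizes regularity in the same way as the eigenfunctions of $P$. As a consequence, for every smooth real time-periodic potential on every closed surface and almost every frequency, $L_\omega$ is globally hypoelliptic and all Sobolev norms of smooth solutions of the Schr\"odinger equation are bounded in time. The same holds in the Schwartz space for globally elliptic operators of order $m\geq 2n$ on $\R^n$, including the harmonic oscillator on $\R$. The proof rests on a localization theorem for pencils of Hermitian matrices.
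\end{abstract}

\begin{keyword}
periodic equations \sep global hypoellipticity \sep Floquet theory \sep growth of Sobolev norms \sep localization
\MSC[2020] Primary 35H10, 35B10, 35Q41, 81Q10
\end{keyword}

\end{frontmatter}

\section{Introduction}

The link between global hypoellipticity and Diophantine approximation was found by Greenfield and Wallach \cite{GW} for constant vector fields on the torus. Hounie \cite{Hou} carried it over to abstract evolution operators with time in $\T=\R/2\pi\Z$, and closed manifolds were treated in \cite{AGK}. In \cite{AC}, de \'Avila Silva and Cappiello characterized the global hypoellipticity of
$$
D_t+c(t)P(x,D_x),\qquad D_t=-i\partial_t,
$$
on $\T\times\R^n$ in Gelfand-Shilov classes, for globally elliptic $P$. Solvability, systems and complexes followed in \cite{AC2,ACK,ACKT}. Recently Coriasco, Kleinhenz and Wunsch \cite{CKW} proved that $D_t+\alpha P$ is globally hypoelliptic for almost every $\alpha$. All these results rest on separation of variables: the eigenfunctions of $P$ turn the equation into a sequence of ordinary differential equations. A potential $V(t,x)$ is enough to destroy this structure.

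Our purpose is to develop the theory when the variables do not separate. We consider
\begin{equation}\label{L}
L_\omega=\omega D_t+P+V(t),\qquad t\in\T,\quad \omega>0,
\end{equation}
where the eigenvalues of $P$ satisfy $\lambda_j\geq c_0j$ and $V(t)$ is bounded, self-adjoint and smooth in $t$. This covers the Laplacian of any closed surface, and globally elliptic operators of order $m\geq2n$ on $\R^n$.

The main result, Theorem \ref{main}, is a Floquet theorem. For almost every $\omega$ there are smooth periodic solutions of $L_\omega\Phi_j=\nu_j\Phi_j$ which form an orthonormal basis at each time. The passage between this basis and the eigenbasis of $P$ loses an arbitrarily small number of derivatives. When $V$ is also smooth in space, the expansion
$$
u(t,x)=\sum_{j\geq1}u_j(t)\Phi_j(t,x)
$$
takes the place of the one used in \cite{AC}, and it has two consequences.
\begin{itemize}
\item The operator $L_\omega-\lambda$ is globally hypoelliptic if and only if $\lambda$ is not a Liouville number with respect to $\{\nu_j\}$. In particular, $L_\omega$ is globally hypoelliptic for almost every $\omega$ (Theorem \ref{GH}).
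\item For almost every $\omega$, every smooth solution of
\begin{equation}\label{schr}
i\partial_t\psi=(P+V(\omega t))\psi,\qquad t\in\R,
\end{equation}
is bounded and almost periodic in all Sobolev spaces (Corollary \ref{bounded}).
\end{itemize}

The stability problem for \eqref{schr} goes back to Enss and Veseli\'c \cite{EV}. Howland \cite{How} excluded absolutely continuous Floquet spectrum when the gaps of $P$ grow. Floquet bases have been constructed by KAM methods, see for instance \cite{Com,DLSV,Wang,GT,EK}. For the harmonic oscillator with non-decaying potentials, a question raised by Eliasson, see \cite{LW,HW}. These methods need a small perturbation and precise information on the spectrum of $P$. For large potentials, bounds of the form $\langle t\rangle^\epsilon$ on Sobolev norms are known on tori \cite{Bou} and for other integrable systems \cite{BGMR,BL}. On a general surface, the published bounds known to us are polynomial in time, cf. \cite{MR}. Some frequencies must be discarded, because bounded periodic perturbations of the harmonic oscillator can cause polynomial growth at resonance \cite{Del,Mas}. We also recall that pure point Floquet spectrum alone does not bound the energy \cite{OS}.

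Let us describe the method. Fourier series in $t$ turn $L_\omega$ into an operator on the lattice $\Z$. We use the multiscale scheme of Anderson localization, with elimination of double resonances \cite{FS,DK}. Since there is no small parameter and no randomness, the difficulty is to start the induction. To this end we make $\omega$ complex and form the Green potential of the non-real roots of a Hermitian pencil. A trace formula bounds its mass, and superharmonicity forces it to change little between most consecutive scales. Comparing three such scales shows that the local spectral measures of the pencil are almost purely atomic. Analyticity in a parameter was used by Denisov \cite{Den} to control Sobolev norms for typical values of that parameter. The non-real roots of Hermitian pencils also appear in the work of Hein\"avaara \cite{Hei}, and we make use of the Weyl calculus of Anderson \cite{And}.

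Section \ref{sec-spaces} introduces the spaces and states the Floquet theorem. Section \ref{sec-pencil} contains the theorem on matrices and can be read independently. Section \ref{sec-barriers} carries out the multiscale analysis, and Section \ref{sec-proof} completes the proof of Theorem \ref{main}. Global hypoellipticity is treated in Section \ref{sec-GH}. We work throughout with smooth or Schwartz functions, and no Gelfand-Shilov estimates are claimed.

\section{The spaces $\F$ and $\F'$ and the Floquet operator}\label{sec-spaces}

Let $P\geq1$ be a self-adjoint operator on a Hilbert space $\cH$, with an orthonormal basis of eigenvectors $\{\varphi_j\}_{j\geq1}$ and eigenvalues $\lambda_1\leq\lambda_2\leq\dots$. Our standing assumptions are
\begin{equation}\label{hyp}
\lambda_j\geq c_0j\ \text{ for some }c_0>0,\qquad V\in C^\infty(\T;\mathcal L(\cH)),\qquad V(t)^*=V(t).
\end{equation}
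For $s\in\R$ let $\cH^s$ be the Sobolev space with norm $\|P^s\cdot\|$. We set $\F=\bigcap_sC^\infty(\T;\cH^s)$ and denote its antidual by $\F'$.

\begin{definition}
The perturbation $V$ is \emph{regular} if $V\in C^\infty(\T;\mathcal L(\cH^s))$ for all $s\in\R$. We put $\cI=\R$ if $V$ is regular, and $\cI=[-1,1]$ otherwise.
\end{definition}

\begin{example}\label{examples}
Weyl's law gives $\lambda_j\geq c_0j$ in the following cases.
\begin{enumerate}
\item[a)] $P=1-\Delta_g$ on a closed Riemannian surface $\Sigma$. Every real $V\in C^\infty(\T\times\Sigma)$ is regular, $\cH^s=H^{2s}(\Sigma)$ and $\F=C^\infty(\T\times\Sigma)$.
\item[b)] $P=\sum_{|\alpha|+|\beta|\leq m}c_{\alpha\beta}x^\beta D_x^\alpha\geq1$ is self-adjoint and globally elliptic on $\R^n$, with $m\geq2n$. For $n=1$ every order is allowed. Every real smooth $V(t,x)$ which is bounded with all its derivatives is regular, and $\F$ is the Schwartz space $\mathscr S(\T\times\R^n)$.
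\item[c)] $P=1-\Delta$ with Dirichlet conditions on any bounded open subset of $\R^2$. Here, as in a) and b), every real $V\in C^\infty(\T;L^\infty)$ satisfies \eqref{hyp}.
\end{enumerate}
\end{example}

\subsection{Floquet expansion for the spaces $\F$ and $\F'$}

\begin{theorem}\label{main}
Assume \eqref{hyp}. For almost every $\omega>0$ there are $\nu_j\in[0,\omega)$ and $\Phi_j\in C^\infty(\T;\cH^1)$, $j\geq1$, with the following properties.
\begin{enumerate}
\item[i)] $L_\omega\Phi_j=\nu_j\Phi_j$, and $\{\Phi_j(t)\}_{j\geq1}$ is an orthonormal basis of $\cH$ for every $t$.
\item[ii)] Let $W(t)$ be the unitary operator with $W(t)\varphi_j=\Phi_j(t)$. For all $s<s'$ in $\cI$, both $W(t)$ and $W(t)^*$ are bounded from $\cH^{s'}$ to $\cH^s$, uniformly in $t$.
\end{enumerate}
\end{theorem}

Sections \ref{sec-pencil}--\ref{sec-proof} are devoted to the proof. We first draw two consequences, for $\omega$ as in the theorem. Let $\mathsf N$ be the bounded operator given by $\mathsf N\varphi_j=\nu_j\varphi_j$.

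\begin{corollary}\label{bounded}
Let $0\leq s<s'$ belong to $\cI$. Every solution of \eqref{schr} with $\psi(0)\in\cH^{s'}$ is almost periodic with values in $\cH^s$, and
$$
\sup_{t\in\R}\|\psi(t)\|_{\cH^s}\leq C_{s,s'}\|\psi(0)\|_{\cH^{s'}}.
$$
\end{corollary}

\begin{proof}
The functions $e^{-i\nu_jt}\Phi_j(\omega t)$ solve \eqref{schr}. Hence
$$
\psi(t)=W(\omega t)e^{-it\mathsf N}W(0)^*\psi(0).
$$
Applying ii) twice, with an intermediate exponent, gives the bound. It also shows that the expansion of $\psi$ in these solutions converges in $\cH^s$ uniformly on $\R$.
\end{proof}

\begin{theorem}\label{expansion}
Let $V$ be regular. Then $u\in\F$ if and only if $u=\sum_ju_j(t)\Phi_j(t)$ with
\begin{equation}\label{decay}
\sup_{t\in\T}|\partial_t^ru_j(t)|\leq C_{r,p}\lambda_j^{-p}\qquad\text{for all }r,p,j.
\end{equation}
The map $(Wu)(t)=W(t)u(t)$ is an automorphism of $\F$ and of $\F'$, and
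$$
W^*L_\omega W=\omega D_t+\mathsf N .
$$
\end{theorem}

\begin{proof}
We have $\|\partial_t^r\Phi_j(t)\|_{\cH^s}\leq C_{r,s}\lambda_j^{r+s+1}$ for all $s\in\R$. For $r=0$ this follows from ii), and for $r\geq1$ by induction from $\omega D_t\Phi_j=(\nu_j-P-V)\Phi_j$. Large negative $s$ gives \eqref{decay} for $u_j(t)=\langle u(t),\Phi_j(t)\rangle$ when $u\in\F$. Positive $s$, together with $\lambda_j\geq c_0j$, shows that the series converges in $\F$ under \eqref{decay}. The same characterization holds with $\varphi_j$ in place of $\Phi_j$. So $W$ and $W^*$ are continuous on $\F$, and on $\F'$ by duality. The last identity follows from i).
\end{proof}

\subsection{The Floquet operator on the lattice}

We identify $\cK=L^2(\T,dt/2\pi;\cH)$ with $\ell^2(\Z;\cH)$ by writing $u=\sum_ku_ke^{-ikt}$, and we call the integers $k$ \emph{sites}. If $V=\sum_kV_ke^{-ikt}$, then
$$
(L_\omega u)_k=(P-\omega k)u_k+\sum_lV_{k-l}u_l .
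$$
Let $K=K_\omega$ be the self-adjoint realization of $L_\omega$ on the domain of the diagonal operator $\omega D_t+P$. For $\Lambda\subset\Z$ we write $\|u\|_\Lambda=\|\one_\Lambda u\|$. For a finite interval $\Lambda$, we denote by $K_\Lambda$ the compression of $K$ to $\ell^2(\Lambda;\cH)$. The symbol $O(M^{-\infty})$ stands for a quantity bounded by $C_pM^{-p}$ for every $p$. Three elementary facts will be used repeatedly.

First, translation by $k_0$ sites conjugates $K-E$ to $K-(E-\omega k_0)$.

Second, by \eqref{hyp} and the min-max principle, $K_\Lambda$ has at most
\begin{equation}\label{count}
C|\Lambda|\big(1+|E|+\omega\max_{k\in\Lambda}|k|\big)
\end{equation}
eigenvalues below $E$.

Third, $\|V_k\|=O(|k|^{-\infty})$, so that $\|\one_\Lambda V\one_{\Lambda'}\|=O(d^{-\infty})$ when $\dist(\Lambda,\Lambda')\geq d$. Suppose that $\chi:\Z\to[0,1]$ has Lipschitz constant $\theta$ and is constant on $[k-d,k+d]$ for every $k\notin Z$. Then Schur's test gives
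\begin{equation}\label{comm}
\|[V,\chi]u\|\leq C\theta\|u\|_Z+O(d^{-\infty})\|u\|.
\end{equation}

\begin{lemma}\label{negative}
Fix $\omega>0$ and an integer $p\geq1$. For $M$ large, $\lambda\in[0,\omega]$ and $u\in\Dom K$,
$$
\|u\|_{\{k\leq-M/2\}}\leq M^{-p}\|u\|+\|(K-\lambda)u\|.
$$
\end{lemma}

\begin{proof}
For $0\leq i\leq p+1$ let $a_i$ be the norm of $u$ on $\{k\leq-M/2+iM/(4p+4)\}$. On these sets $P-\omega k-\lambda\geq\omega M/8$. Therefore
$$
a_i\leq CM^{-1}\big(\|(K-\lambda)u\|+a_{i+1}+O(M^{-\infty})\|u\|\big),\qquad 0\leq i\leq p,
$$
and the claim follows by iteration.
\end{proof}

\begin{lemma}\label{resonances}
\begin{enumerate}
\item[a)] For almost every $\omega$ the following holds for all large integers $R$. If $\Lambda,\Lambda'\subset[-R,R]$ are disjoint intervals and $\lambda\in[0,\omega]$, then $\lambda$ is at distance at least $R^{-10}$ from one of the sets $\spec K_\Lambda$, $\spec K_{\Lambda'}$.
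\item[b)] Fix $\lambda\in\R$. For almost every $\omega$, $\dist(\lambda,\spec K_{[1,R]})\geq R^{-10}$ for all large integers $R$.
\end{enumerate}
\end{lemma}

\begin{proof}
Restrict $\omega$ to a bounded interval, and let $E_i^\Lambda(\omega)$ be the eigenvalues of $K_\Lambda$ in increasing order. By min-max, the difference quotients of $-E_i^\Lambda$ lie in $[\min\Lambda,\max\Lambda]$. Thus $E_i^\Lambda-E_j^{\Lambda'}$ is monotone, with slope at least $1$ in absolute value. Its modulus is smaller than $2R^{-10}$ only on a set of measure at most $4R^{-10}$. By \eqref{count}, only $i,j\leq CR^2$ matter, and there are $O(R^4)$ pairs of intervals. So a) fails at a given $R$ on a set of measure $O(R^{-2})$, and the Borel-Cantelli lemma applies. For b), use in the same way that $-E_i^{[1,R]}$ has slope at least $1$.
\end{proof}

\section{Pencils of Hermitian matrices}\label{sec-pencil}

In this section $X,Y,V$ are Hermitian $N\times N$ matrices and $H=Y+V$. We assume that, for a constant $C_0\geq1$ and a large parameter $M$,
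\begin{equation}\label{mat}
\begin{gathered}
XY=YX,\qquad \|V\|+\|[X,V]\|+\|[X,[X,V]]\|\leq C_0,\\
\|X\|+\|Y\|\leq C_0M,\qquad N\leq C_0M^2.
\end{gathered}
\end{equation}

\begin{theorem}\label{pencil}
Let $\Omega\subset\R$ be a bounded interval and $c,r,\delta\in(0,1/2)$. There are $C$ and $M_0$, depending only on these data and on $C_0$, with the following property. If $M\geq M_0$, there are an integer $\tau\in[M^{c/3},M^c]$ and a set $\Omega'$ with $|\Omega'|\leq C(\log M)^{-1/12}$ such that, for each $s\in\Omega\setminus\Omega'$,
\begin{equation}\label{atomic}
\big\|\one_{[x-2\tau,x+2\tau]}(X)\,\one_{[E-r/\tau,E+r/\tau]}(H+sX)\big\|\leq\delta
\end{equation}
for all $(E,x)\in\R^2$ outside a set of area at most $25C_0rM^2$.
\end{theorem}

The essential point is that the bound on the area does not depend on $\delta$. The proof requires four lemmas.

\subsection{The Green potential of the non-real roots}

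For $(x,y)\in\R^2$ with $x\notin\spec X$, consider the polynomial
$$
p(\zeta)=\det\big(H-y+\zeta(X-x)\big).
$$
Let $\zeta_l=\zeta_l(x,y)$ be its roots with $\Im\zeta_l>0$, counted with multiplicity, and set
$$
w(\zeta;x,y)=\sum_l\log\left|\frac{\zeta-\overline{\zeta_l}}{\zeta-\zeta_l}\right|,\qquad \Im\zeta>0 .
$$
This function is nonnegative and superharmonic in $\zeta$. Factoring $p$ shows that $w+\log|p|$ is the Poisson integral of the restriction of $\log|p|$ to $\R$.

To a point $\zeta=s+i\tau^{-2}$, with $\tau>0$, we attach the matrices
$$
A=\tau(H+sX),\qquad B=X/\tau,\qquad D=A+iB,
$$
and the following coordinates on the $(x,y)$-plane:
$$
a=\tau(y+sx),\qquad b=x/\tau,\qquad z=a+ib .
$$
They preserve the area element, which we denote by $dz$. Note that $[A,B]=[V,X]$ does not depend on $\zeta$. Let $\Delta_\zeta=\partial_a^2+\partial_b^2$, and let $\sigma_\zeta$ be the counting measure of the eigenvalues $z_1,\dots,z_N$ of $D$. Finally, define a distribution $\mu$ by
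\begin{equation}\label{weyl}
\mu(\phi)=\int\hat\phi(\xi)\Tr e^{i(\xi_1A+\xi_2B)}\,d\xi,\quad\text{where }\ \phi=\int\hat\phi(\xi)e^{i(\xi_1a+\xi_2b)}\,d\xi .
\end{equation}
The pairs $(A,B)$ and $(a,b)$ are obtained from $(X,H)$ and $(x,y)$ by the same linear map. Hence $\mu$, as a distribution on the $(x,y)$-plane, does not depend on $\zeta$.

\begin{lemma}\label{potential}
The function $w(\zeta;\cdot)$ vanishes unless $|z|\leq\|D\|$ and $|x|,|y|\leq2C_0M$. Moreover
\begin{gather}
\Delta_\zeta w(\zeta;\cdot)=2\pi(\mu-\sigma_\zeta),\label{laplace}\\
\int w(\zeta;\cdot)\,dz=\frac\pi2\Big(\|D\|_\HS^2-\sum_l|z_l|^2\Big),\label{mass}\\
\int\Big(\sup_{\epsilon>0}\int_\R w(s+i\epsilon;x,y)\,ds\Big)dx\,dy\leq\pi^2\|V\|_\HS^2\leq CM^2.\label{trace}
\end{gather}
\end{lemma}

\begin{proof}
Suppose that $(H-y+\zeta_l(X-x))e=0$ with $\|e\|=1$ and $\Im\zeta_l>0$. Taking the scalar product with $e$ gives $x=\langle Xe,e\rangle$ and $y=\langle He,e\rangle$, hence $z=\langle De,e\rangle$. This proves the first assertion.

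In the Poisson integral, write the real variable as $s+\tau^{-2}\tan\theta$. Since $\log(2\cos\theta)$ has mean zero on $(-\pi/2,\pi/2)$, we obtain
\begin{equation}\label{wU}
\begin{gathered}
w=U(z)-\log|\det(D-z)|,\\
U(z)=\frac1\pi\int_{-\pi/2}^{\pi/2}\log\big|\det\big(2(A-a)\cos\theta+2(B-b)\sin\theta\big)\big|\,d\theta .
\end{gathered}
\end{equation}
The Fourier transform of $(\log|t|)''$ is $\pi|\rho|$. So for $\lambda\in\R$ and $e_\theta=(\cos\theta,\sin\theta)$,
$$
\int\log|\lambda-e_\theta\cdot(a,b)|\,\Delta_\zeta\phi\,dz=2\pi^2\int_\R|\rho|\,\hat\phi(\rho e_\theta)e^{i\rho\lambda}\,d\rho .
$$
Sum over the eigenvalues $\lambda$ of $A\cos\theta+B\sin\theta$ and average in $\theta$. This gives $\Delta_\zeta U=2\pi\mu$, and \eqref{laplace} follows.

For $\alpha\in\C$ and $\lambda\in\R$ of modulus at most $R$, the logarithmic potentials of the disc and of the semicircle law are
$$
\int_{|z|<R}\log|z-\alpha|\,dz=c_R+\frac\pi2|\alpha|^2,\qquad
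\int_{|z|<R}\log|2(\lambda-e_\theta\cdot(a,b))|\,dz=c_R+\pi\lambda^2,
$$
with the same constant $c_R$. The mean in $\theta$ of $\Tr(A\cos\theta+B\sin\theta)^2$ is $\frac12\|D\|_\HS^2$. Integrating \eqref{wU} over a large disc yields \eqref{mass}.

For \eqref{trace}, we use the identities
$$
\int_\R w(s+i\epsilon)\,ds=2\pi\sum_l\min(\epsilon,\Im\zeta_l),\qquad
\lim_{\epsilon\to\infty}\epsilon\,w(i\epsilon)=2\sum_l\Im\zeta_l .
$$
Let $E_l$ be the eigenvalues of $H+i\epsilon X$. The real part of $\Tr(H+i\epsilon X)^2=\sum E_l^2$, combined with \eqref{mass}, gives
$$
\epsilon\int w(i\epsilon;\cdot)\,dz=\frac\pi2\Big(\|H+i\epsilon X\|_\HS^2-\sum_l|E_l|^2\Big)=\pi\Big(\Tr H^2-\sum_l(\Re E_l)^2\Big).
$$
Let $H_0$ be the block diagonal part of $H$ with respect to the eigenspaces of $X$. By first order perturbation theory, the numbers $\Re E_l$ converge to the eigenvalues of $H_0$ as $\epsilon\to\infty$. The right hand side thus tends to $\pi\|H-H_0\|_\HS^2$. This is at most $\pi\|V\|_\HS^2$, because $Y$ is block diagonal. By Fatou's lemma, $2\int\sum_l\Im\zeta_l\,dx\,dy\leq\pi\|V\|_\HS^2$, which proves \eqref{trace}.
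\end{proof}

\subsection{Variation between consecutive scales}

Let $J=\lfloor\frac c2\log_2M\rfloor$ and $\Gamma=J^5$. From now on $\zeta=s+i4^{-j}$, that is $\tau=2^j$, and we write $w_j,\Delta_j,\sigma_j$ for the corresponding objects. We regard $w_j$ as a function of $(s,x,y)$, and we put $w_j^\Gamma=\min(w_j,\Gamma)$.

\begin{lemma}\label{fatou}
We have
$$
\frac1J\sum_{j=J-1}^{2J-1}\int_\Omega\int|w_j^\Gamma-w_{j+1}^\Gamma|\,dz\,ds\leq CM^2\Big(\frac{\log J}J\Big)^{1/2}.
$$
\end{lemma}

\begin{proof}
Define $\Psi$ on $[0,\Gamma]$ by $\Psi(0)=0$ and $\Psi'(\alpha)=\log\frac{1+\Gamma}{1+\alpha}\geq0$. From $t\log t-t+1\geq(\sqrt t-1)^2$ we get
\begin{equation}\label{bregman}
\big(\sqrt{1+\alpha}-\sqrt{1+\beta}\big)^2\leq\Psi(\alpha)-\Psi(\beta)+\Psi'(\alpha)(\beta-\alpha).
\end{equation}
Fix $(x,y)$, and set $q_j=(1+w_j^\Gamma)^{1/2}$ and $I_j=\int_\R\Psi(w_j^\Gamma)\,ds$. For $j<j'$ let $\mathcal P_{jj'}$ be the Poisson kernel of height $4^{-j}-4^{-j'}$. The function $\min(w,\Gamma)$ is bounded, continuous and superharmonic, so $\mathcal P_{jj'}*w_{j'}^\Gamma\leq w_j^\Gamma$. Integrating \eqref{bregman} with $\alpha=w_j^\Gamma(s)$ and $\beta=w_{j'}^\Gamma(s')$, we find
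$$
\iint\mathcal P_{jj'}(s-s')\big(q_j(s)-q_{j'}(s')\big)^2\,ds\,ds'\leq I_j-I_{j'} .
$$
Apply this to the pairs $(j,j+2)$ and $(j+1,j+2)$. As $\mathcal P_{j+1,j+2}\leq5\mathcal P_{j,j+2}$, the triangle inequality gives
$$
\int_\R(q_j-q_{j+1})^2\,ds\leq12(I_j-I_{j+2}).
$$
The sum in $j$ telescopes, and $0\leq I_j\leq\log(1+\Gamma)\int w_j\,ds$. Hence \eqref{trace} yields
$$
\sum_{j\geq0}\iint(q_j-q_{j+1})^2\,dz\,ds\leq CM^2\log J .
$$
By \eqref{trace} again, the integral of $(q_j+q_{j+1})^2$ over $\Omega\times\{|x|,|y|\leq2C_0M\}$ is at most $CM^2$. Since $w_j^\Gamma-w_{j+1}^\Gamma=q_j^2-q_{j+1}^2$, the Cauchy-Schwarz inequality concludes the proof.
\end{proof}

To remove the truncation we use the following theorem of Kachkovskiy and Safarov \cite{KS}. \emph{For every square matrix $D$ there is a normal matrix $D_0$ with $\|D-D_0\|\leq C\|[D,D^*]\|^{1/2}$, where $C$ is an absolute constant.}

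\begin{lemma}\label{truncation}
Let $J-1\leq j\leq2J$, and let $Q(z_0)$ be the disc $\{|z-z_0|\leq10\}$ in the coordinates attached to $(s,j)$. Then
$$
\int_{Q(z_0)}(w_j-w_j^\Gamma)\,dz\leq C/J
$$
for all $(s,z_0)\in\Omega\times\C$ outside a set of measure at most $CM^2/J$.
\end{lemma}

\begin{proof}
Write $D_z=D-z$ and $G=D_z^{-1}D_z^*$. The matrix appearing in the definition of $U$ in \eqref{wU} equals $e^{-i\theta}D_z+e^{i\theta}D_z^*$. By Jensen's formula, $w_j$ is therefore the sum of $\log^+|\lambda|$ over the eigenvalues $\lambda$ of $G$. Since $\|[D,D^*]\|\leq2C_0$,
$$
GG^*\leq1+2C_0D_z^{-1}(D_z^*)^{-1}.
$$
Weyl's inequality between eigenvalues and singular values gives
$$
w_j(z)\leq\tfrac12\log\det(D_zD_z^*+2C_0)-\log|\det D_z| .
$$
Let $\{e_p\}$ be an orthonormal eigenbasis of $D_0$, and $c_p=\langle De_p,e_p\rangle$. Then $\|D_z^*e_p\|^2\leq|z-c_p|^2+C$. By Hadamard's inequality,
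$$
0\leq w_j\leq\tilde w:=F-\log|\det D_z|,\qquad F(z)=\tfrac12\sum_p\log(|z-c_p|^2+C).
$$
We have $\|D\|\leq CM^{3/2}$ and $\sum|c_p|^2\leq\|D\|_\HS^2$. The formula for the potential of a disc, together with \eqref{mass}, gives
$$
\int_{|z|<M^2}\tilde w\,dz\leq\int w_j\,dz+CN\log M .
$$
By \eqref{trace}, the integral of the right hand side over $s\in\Omega$ is at most $CM^2J$.

As $F$ is subharmonic, the mean value inequality implies
$$
w_j(z)\leq\frac1\pi\int_{|z'-z|<1}\tilde w(z')\,dz'+\sum_l\log^+\frac1{|z-z_l|}.
$$
We may suppose that $|z_0|\leq M^2/2$, since otherwise $w_j=0$ on $Q(z_0)$. Let $Q^*$ be the disc of radius $11$ about $z_0$. By Chebyshev's inequality, $\int_{Q^*}\tilde w\leq J^2$ and $\sigma_j(Q^*)\leq J$ outside a set of $(s,z_0)$ of measure $CM^2/J$. When both bounds hold, $\|w_j\|_{L^2(Q(z_0))}\leq CJ^2$. It remains to note that $w_j-w_j^\Gamma\leq w_j^2/\Gamma$.
\end{proof}

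\subsection{The local spectral measure}

Let $\{e_p\}$ and $\{f_q\}$ be orthonormal eigenbases of $A$ and $B$, with eigenvalues $a_p$ and $b_q$. The positive measure
$$
m_j=\sum_{p,q}|\langle e_p,f_q\rangle|^2\,\delta_{(a_p,b_q)}
$$
satisfies $m_j(I\times I')=\|\one_{I'}(B)\one_I(A)\|_\HS^2$. It is given by \eqref{weyl} with $\Tr(e^{i\xi_1A}e^{i\xi_2B})$ in place of $\Tr e^{i(\xi_1A+\xi_2B)}$. We show that $m_j$ is close to $\mu$ at most scales. For a function $\phi(a,b)$ we write $\phi_z=\phi(\cdot-z)$, in the coordinates attached to $(s,j)$.

\begin{lemma}\label{ordering}
For every $\phi\in C_c^\infty(\R^2)$ and every $s\in\R$,
$$
\frac1J\sum_{j=J}^{2J-1}\int|\mu(\phi_z)-m_j(\phi_z)|\,dz\leq C_\phi NJ^{-1/12}.
$$
\end{lemma}

\begin{proof}
Let $\Theta=i[A,B]=i[V,X]$, and write $B(t)=e^{itA}Be^{-itA}$ and $\Theta(t)=B'(t)=e^{itA}\Theta e^{-itA}$. We have $\|B(t)-B\|\leq C_0|t|$ and $\|[B(t),\Theta(t)]\|\leq C_0/\tau$. Hence
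\begin{equation}\label{double}
\|[B,\Theta(t)]\|\leq C(|t|+1/\tau).
\end{equation}
For $\rho\in[0,1]$ put $t=(\rho-\frac12)\xi_1$ and
$$
\cU_\rho(\xi)=e^{-i\xi_1A/2}\,e^{i\rho(\xi_1A+\xi_2B)}\,e^{-itA}\,e^{-i\rho\xi_2B}.
$$
Then $\cU_0=1$ and $\Tr e^{i(\xi_1A+\xi_2B)}=\Tr(e^{i\xi_1A}\cU_1e^{i\xi_2B})$. Differentiation gives
$$
\partial_\rho\,\cU_\rho=i\,\cU_\rho G_\rho,\qquad G_\rho=\xi_2\,e^{i\rho\xi_2B}\big(B(t)-B\big)e^{-i\rho\xi_2B}=G_\rho^* .
$$
By \eqref{double}, $\|\partial_\xi^\alpha G_\rho\|\leq C\langle\xi\rangle^C$ for $\alpha\in\{0,1\}^2$. Since $\cU_\rho$ is unitary, Duhamel's formula yields
\begin{equation}\label{smoothU}
\|\partial_\xi^\alpha\,\cU_1\|\leq C\langle\xi\rangle^C,\qquad\alpha\in\{0,1\}^2 .
\end{equation}

Next we show that $\cU_1$ is close to $1$ on average. Let $t_0=J^{-1/3}$ and $v=t_0^{-1}\int_0^{t_0}\Theta(t')\,dt'$. By \eqref{double} and $\tau\geq2^J$, we have $\|[B,v]\|\leq Ct_0$. If $G_\rho$ is replaced by $\xi_2tv$, the solution of the differential equation equals $1$ at $\rho=1$, because $\int_0^1t\,d\rho=0$. Therefore
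$$
\|\cU_1-1\|_\HS\leq|\xi_2|\int_0^1\|B(t)-B-tv\|_\HS\,d\rho+C\langle\xi\rangle^3t_0\sqrt N .
$$
Take an eigenbasis of $H+sX$, with eigenvalues $E_p$; it does not depend on $j$. In this basis the entries of $B(t)-B-tv$ are
$$
t\big(g(t\lambda)-g(t_0\lambda)\big)\Theta_{pp'},\qquad g(\lambda)=\frac{e^{i\lambda}-1}{i\lambda},\quad\lambda=2^j(E_p-E_{p'}).
$$
The factor multiplying $\Theta_{pp'}$ is bounded by $C\langle t\rangle^2\min(|\lambda|,|t_0\lambda|^{-1})$. The sum over $j$ of its square is thus at most $C\langle t\rangle^4/t_0$. It follows that
\begin{equation}\label{smallU}
\frac1J\sum_{j=J}^{2J-1}\|\cU_1-1\|_\HS^2\leq C\langle\xi\rangle^6N\Big(\frac1{Jt_0}+t_0^2\Big)=2C\langle\xi\rangle^6NJ^{-2/3}.
\end{equation}

Now let $\Xi_{pq}(\xi)=\hat\phi(\xi)\langle(\cU_1-1)f_q,e_p\rangle$, so that
$$
\mu(\phi_z)-m_j(\phi_z)=\sum_{p,q}\langle e_p,f_q\rangle\int\Xi_{pq}(\xi)\,e^{i\xi_1(a_p-a)+i\xi_2(b_q-b)}\,d\xi .
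$$
The weight $(\langle a\rangle\langle b\rangle)^{-3/4}$ is square integrable. By the inequalities of Cauchy-Schwarz and H\"older and by Plancherel's theorem, the $L^1(dz)$ norm of the last integral is at most
$$
C\|\Xi_{pq}\|_{L^2}^{1/4}\Big(\sum_{\alpha\in\{0,1\}^2}\|\partial^\alpha\Xi_{pq}\|_{L^2}\Big)^{3/4}.
$$
We sum over $p,q$, using H\"older's inequality, $\sum|\langle e_p,f_q\rangle|^2=N$ and \eqref{smoothU}. This gives
$$
\int|\mu(\phi_z)-m_j(\phi_z)|\,dz\leq C_\phi N^{7/8}\Big(\int|\hat\phi|^2\,\|\cU_1-1\|_\HS^2\,d\xi\Big)^{1/8}.
$$
Averaging in $j$ and using \eqref{smallU} proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{pencil}]
In the coordinates attached to $(s,j)$ we have $\Delta_{j\pm1}=4^{\mp1}\partial_a^2+4^{\pm1}\partial_b^2$. Hence $\Delta_{j+1}+\Delta_{j-1}=\frac{17}4\Delta_j$. Applying \eqref{laplace} at the three scales gives
$$
\frac1{2\pi}\sum_\pm\Delta_{j\pm1}(w_j-w_{j\pm1})=\frac94\,\mu-\frac{17}4\,\sigma_j+\sigma_{j+1}+\sigma_{j-1}.
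$$
Choose a smooth $\phi\geq0$ equal to $1$ on $[-r,r]\times[-2,2]$ and supported in $[-2r,2r]\times[-3,3]$. Testing the identity against $\phi_z$, we obtain
\begin{align*}
m_j(\phi_z)\leq{}&2\sigma_j(\phi_z)+|\mu(\phi_z)-m_j(\phi_z)|+C\sum_\pm\int_{\supp\phi_z}|w_j^\Gamma-w_{j\pm1}^\Gamma|\\
&+C\sum_{|j'-j|\leq1}\int_{\supp\phi_z}(w_{j'}-w_{j'}^\Gamma).
\end{align*}
By Lemmas \ref{fatou} and \ref{ordering}, there is $j\in[J,2J)$ for which the integrals of the second and third terms over $(s,z)\in\Omega\times\C$ are at most $CM^2J^{-1/12}$. We take $\tau=2^j$, which lies in $[M^{c/3},M^c]$. Lemma \ref{truncation} controls the fourth term, because $\supp\phi_z$ lies within distance $10$ of $z$ in each of the three coordinate systems.

Consequently, for large $M$, we have $m_j(\phi_z)\leq2\sigma_j(\phi_z)+\delta^2$ outside a set of $(s,z)$ of measure $CM^2J^{-1/12}$. Let $\Omega'$ consist of those $s$ for which the section of this set has area greater than $C_0rM^2$. Then $|\Omega'|\leq CJ^{-1/12}$.

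For each $s$ the measure $\sigma_j$ has at most $N$ atoms, so $\sigma_j(\phi_z)=0$ outside a set of area $24rN$. Finally, the square of the left hand side of \eqref{atomic} is at most $m_j(\phi_z)$ with $z=\tau E+ix/\tau$.
\end{proof}

\section{Construction of barriers}\label{sec-barriers}

We return to the operator $K$ and show that there are many sites at which it can be cut with negligible error.

\begin{theorem}\label{barriers}
For almost every $\omega>0$ the following holds. Given $\epsilon\in(0,1)$ and $p\geq1$, for all large $M$ and all $\lambda\in[0,\omega]$ there is a site $k_*\in[M,M^{1+\epsilon}]$ such that
\begin{equation}\label{barrier}
\|[V,\one_{(-\infty,k_*]}]u\|\leq M^{-p}\|u\|+M^3\|(K-\lambda)u\|,\qquad u\in\Dom K .
\end{equation}
\end{theorem}

Fix $\Omega=[\omega_-,\omega_+]\subset(0,\infty)$ and $c=1/200$. In this section the constants $C$ depend only on $P$, $V$ and $\Omega$, unless a further dependence is indicated. Given $M$ and an integer $\tau\in[M^{c/3},M^c]$, an \emph{$\ell$-block} is an interval of $\ell\tau$ sites.

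\begin{definition}
An $\ell$-block $\Lambda$ is \emph{opaque} at $(\omega,E)$ if it contains an interval $Z$ of $\tau$ sites, called its \emph{core}, such that
$$
\|u\|_Z\leq\ell^{-15}\|u\|+\ell^{15}\tau\|(L_\omega-E)u\|_\Lambda
$$
for all $u\in\cK$ with components $u_k\in\cH^1$. We denote by $\beta_\omega(\ell)$ the proportion, in Lebesgue measure, of the energies $E\in[M,2M]$ at which $[0,\ell\tau)$ is not opaque.
\end{definition}

\subsection{The initial scale}

\begin{lemma}\label{initial}
Let $\ell$ be a fixed, sufficiently large integer. For all large $M$ there is an integer $\tau\in[M^{c/3},M^c]$ such that $\beta_\omega(\ell)\leq C\ell^{-1/4}$ for all $\omega\in\Omega$ outside a set of measure $C_\ell(\log M)^{-1/12}$.
\end{lemma}

\begin{proof}
Let $\Pi$ be the orthogonal projection onto the span of the vectors $e^{-ikt}\varphi_j$ with $|k|\leq2M$ and $\lambda_j\leq(4\omega_++3)M$. The compressions $X$, $Y$ and $\Pi V\Pi$ of $D_t$, $P$ and $V$ to its range satisfy \eqref{mat}, with $C_0$ independent of $M$. Write $K_\Pi=\Pi K\Pi$. We apply Theorem \ref{pencil} with $r=\ell^{-1/4}$ and $\delta=\ell^{-16}$, and we take $\omega\notin\Omega'$.

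Given $x\in[-M,0]$, translate the block $[0,\ell\tau)$ to a block $\Lambda$ with middle site $k_0=\lfloor-x\rfloor$. This replaces $E$ by an energy $E'$, and the map $(E,x)\mapsto(E',x)$ preserves area. So for all $E\in[M,2M]$ outside a set of measure $25C_0rM$, we can choose $x$ such that \eqref{atomic} holds at $(E',x)$. If $Z$ is an interval of $\tau$ sites containing $k_0$, then
\begin{equation}\label{gap}
\|\one_Z\,\one_{[E'-r/\tau,E'+r/\tau]}(K_\Pi)\|\leq\ell^{-16}.
\end{equation}
It suffices to deduce that $\Lambda$ is opaque at $(\omega,E')$.

Let $\eta=\ell^{-1/2}\tau^{-1}$ and $\mathcal R=(K_\Pi-E'+i\eta)^{-1}$. On the range of $\Pi$,
\begin{equation}\label{parametrix}
1=(i\eta\mathcal R)^{64}+\mathcal G\,(K_\Pi-E'),\qquad\mathcal G=\sum_{q=0}^{63}(i\eta\mathcal R)^q\mathcal R .
\end{equation}
By \eqref{gap},
$$
\|\one_Z(i\eta\mathcal R)^{64}\|\leq\ell^{-16}+(\eta\tau/r)^{64}=2\ell^{-16}.
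$$
All iterated commutators of $X$ with $K_\Pi$ are bounded uniformly in $M$. Leibniz' rule then gives $\|\ad_X^p\mathcal G\|\leq C_p\eta^{-p-1}$ for $p\geq0$.

Let $Z'=\{|k-k_0|>\ell\tau/8\}$. The operator $X+k_0$ has modulus at most $\tau$ on $Z$ and at least $\ell\tau/8$ on $Z'$. Hence $\|[X,T]\|\geq(\ell\tau/16)\|T\|$ whenever $T=\one_ZT\one_{Z'}$. Taking $p=31$, we get
\begin{equation}\label{far}
\|\one_Z\mathcal G\one_{Z'}\|\leq C\eta^{-32}(\ell\tau)^{-31}=C\ell^{-16}\,\ell\tau .
\end{equation}

Choose $\chi:\Z\to[0,1]$ supported in $\Lambda$, equal to $1$ for $|k-k_0|\leq\ell\tau/4$, with Lipschitz constant $C/(\ell\tau)$. Let $f=(L_\omega-E')u$. Then
$$
(K_\Pi-E')\Pi\chi u=\Pi\chi f+\Pi[V,\chi]u-\Pi V(1-\Pi)\chi u .
$$
For $k\in\Lambda$ we have $P-\omega k-E'\geq M$ on the range of $1-\Pi$, so
$$
\|(1-\Pi)\chi u\|\leq CM^{-1}(\|f\|_\Lambda+\|u\|).
$$
The vector $[V,\chi]u$ has norm at most $C\|u\|/(\ell\tau)$, and its norm outside $Z'$ is $O(M^{-\infty})\|u\|$. Apply \eqref{parametrix} to $\Pi\chi u$, and use \eqref{far} and $\|\mathcal G\|\leq64/\eta$. Since $\eta M\to\infty$, for large $M$ we find
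$$
\|u\|_Z\leq C\ell^{-16}\|u\|+C\ell^{1/2}\tau\|f\|_\Lambda .
$$
Thus $\Lambda$ is opaque if $\ell$ is large.
\end{proof}

\subsection{Passage to larger scales}

\begin{lemma}\label{step}
There is $\ell_*$ with the following property. Let $q\geq1$, let $M$ be large in terms of $q$, and let $\ell_*\leq\ell\leq M^c$. Suppose that, at $(\omega,E)$, the block $\Lambda=[0,\ell^2\tau)$ contains $2q+1$ disjoint opaque $\ell$-blocks and
\begin{equation}\label{nonres}
\dist(E,\spec K_\Lambda)\geq\ell^{-4}\tau^{-1}.
\end{equation}
Then $\Lambda$ contains an interval $Z$ of $\tau$ sites such that
$$
\|u\|_Z\leq2\ell^{-10q}\|u\|+2\ell^{20}\tau\|(L_{\omega'}-E')u\|_\Lambda
$$
whenever $|\omega'-\omega|,|E'-E|\leq M^{-1/4}$. In particular, if $q=4$, then $\Lambda$ is an opaque $\ell^2$-block.
\end{lemma}

\begin{proof}
On $\Lambda$, the operators $L_{\omega'}-E'$ and $L_\omega-E$ differ by a diagonal operator of norm at most $2\ell^2\tau M^{-1/4}\leq\ell^{-30}\tau^{-1}$. So at $(\omega',E')$ the opacity estimates hold with $2\ell^{-15}$ in place of $\ell^{-15}$, and $\|(K_\Lambda-E')^{-1}\|\leq2\ell^4\tau$. We work at this point and put $f=(L_{\omega'}-E')u$.

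Label the opaque blocks from left to right as
$$
\Lambda_1^-,\dots,\Lambda_q^-,\ \Lambda_0,\ \Lambda_q^+,\dots,\Lambda_1^+,
$$
and let $Z_i^\pm$ be the core of $\Lambda_i^\pm$. Let $\chi_0=1$. For $1\leq i\leq q$, let $\chi_i$ rise linearly from $0$ to $1$ on the middle half of $Z_i^-$, fall linearly to $0$ on the middle half of $Z_i^+$, and be locally constant elsewhere. We have $(K_\Lambda-E')\chi_iu=\chi_if+\one_\Lambda[V,\chi_i]u$. By \eqref{comm},
$$
\|\chi_iu\|\leq2\ell^4\tau\|f\|_\Lambda+C\ell^4\|u\|_{Z_i^-\cup Z_i^+}+O(M^{-\infty})\|u\| .
$$
The function $\chi_{i-1}$ equals $1$ within distance $\tau/5$ of $\Lambda_i^\pm$. Opacity, applied to $\chi_{i-1}u$, therefore gives
$$
\|u\|_{Z_i^\pm}\leq2\ell^{-15}\|\chi_{i-1}u\|+\ell^{15}\tau\|f\|_\Lambda+O(M^{-\infty})\|u\| .
$$
If $\ell_*$ is large, the two estimates imply
$$
\|\chi_iu\|\leq\ell^{-10}\|\chi_{i-1}u\|+\ell^{20}\tau\|f\|_\Lambda+O(M^{-\infty})\|u\| .
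$$
We iterate $q$ times and take $Z\subset\Lambda_0$, where $\chi_q=1$.
\end{proof}

The next lemma allows us to pass from most energies to all of them.

\begin{lemma}\label{progression}
Let $S\subset\R$ be a bounded set of positive measure, and let $h>0$ be small. The set of $\omega\in\Omega$ for which $\dist(\lambda+\omega\Z,S)\geq h$ for some $\lambda\in\R$ has measure at most $Ch^{-2}|S|^{-1}$.
\end{lemma}

\begin{proof}
Let $g$ be the $1$-periodic tent function of mean $1$ supported within $h/\omega_+$ of $\Z$. Its Fourier coefficients $g_l$ are nonnegative, with sum $\omega_+/h$. For $\omega$ and $\lambda$ as in the statement, $\int_Sg((E-\lambda)/\omega)\,dE=0$. Isolating the term $l=0$ and applying the Cauchy-Schwarz inequality, we obtain
$$
|S|^2\leq\frac{\omega_+}h\sum_{l\neq0}g_l\Big|\int_Se^{2\pi ilE/\omega}\,dE\Big|^2 .
$$
By Plancherel's theorem, the integral of the right hand side over $\omega\in\Omega$ is at most $Ch^{-2}|S|$. Chebyshev's inequality gives the result.
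\end{proof}

\begin{proof}[Proof of Theorem \ref{barriers}]
Let $\ell_0$ be large, and take $\tau$ from Lemma \ref{initial} for $\ell_0$. For $\ell_0\leq\ell\leq M^c$, divide $[0,\ell^2\tau)$ into $\ell$ consecutive $\ell$-blocks.

By translation, each of these fails to be opaque for a proportion at most $\beta_\omega(\ell)+\omega\ell^2\tau/M$ of the energies in $[M,2M]$. By Markov's inequality, for $0\leq q'<\ell$ the energies at which at most $q'$ of them are opaque have proportion at most
\begin{equation}\label{markov}
\frac\ell{\ell-q'}\Big(\beta_\omega(\ell)+\frac{\omega\ell^2\tau}M\Big).
\end{equation}
By \eqref{count}, condition \eqref{nonres} fails for a proportion at most $C\ell^{-2}$ of the energies. Lemma \ref{step} with $q=4$ and \eqref{markov} with $q'=8$ thus give
$$
\beta_\omega(\ell^2)\leq\beta_\omega(\ell)+C/\ell .
$$

From now on let $\ell$ be the largest term of the sequence $\ell_0,\ell_0^2,\ell_0^4,\dots$ not exceeding $M^c$, so that $\ell>M^{c/2}$. Fixing $\ell_0$ large enough, we have $\beta_\omega(\ell)\leq1/4$ for all $\omega\in\Omega$ outside a set $\Omega'$ of measure $C(\log M)^{-1/12}$.

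For $\omega\notin\Omega'$, let $S_\omega$ be the set of $E\in[M,2M]$ at which \eqref{nonres} holds and more than half of the $\ell$-blocks are opaque. By \eqref{markov} with $q'=\ell/2$, we have $|S_\omega|\geq M/3$ for large $M$.

Divide $\Omega$ into $O(1/h)$ intervals of length at most $h=M^{-1/4}$. In each interval not contained in $\Omega'$, choose $\omega_0\notin\Omega'$ and remove the frequencies which Lemma \ref{progression} associates with $S_{\omega_0}$. Together with $\Omega'$, the removed frequencies form a set $\Omega_M$ with
$$
|\Omega_M|\leq C(\log M)^{-1/12}+Ch^{-3}M^{-1}\leq C(\log M)^{-1/12}.
$$

Let $\omega\in\Omega\setminus\Omega_M$ and $\lambda\in[0,\omega]$. There are $k_0\in\Z$, a frequency $\omega_0$ and an energy $E\in S_{\omega_0}$ with $|\omega-\omega_0|\leq h$ and $|\lambda+\omega k_0-E|\leq h$. Apply Lemma \ref{step} at $(\omega_0,E)$ with $q$ large, and translate by $k_0$ sites. For every $p$, and $M$ large in terms of $p$, we obtain an interval $Z\subset[M/2\omega,3M/\omega]$ of $\tau$ sites such that
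$$
\|u\|_Z\leq M^{-p}\|u\|+M\|(K-\lambda)u\| .
$$
If $k_*$ is the middle site of $Z$, then \eqref{comm} gives
\begin{equation}\label{prebarrier}
\|[V,\one_{(-\infty,k_*]}]u\|\leq CM^{-p}\|u\|+CM\|(K-\lambda)u\| .
\end{equation}

Finally, let $M_i=\exp(\exp\sqrt i)$. Then $\sum_i|\Omega_{M_i}|<\infty$, so almost every $\omega\in\Omega$ belongs to only finitely many of the sets $\Omega_{M_i}$. Since $\log M_{i+1}/\log M_i\to1$, for all large $M$ the interval $[M,M^{1+\epsilon}]$ contains $[M_i/2\omega,3M_i/\omega]$ for some $i$. Estimate \eqref{prebarrier} at the scale $M_i$, with $p+1$ in place of $p$, implies \eqref{barrier}. As $\Omega$ was arbitrary, the theorem is proved.
\end{proof}

\section{Proof of the Floquet theorem}\label{sec-proof}

Fix a frequency $\omega$ for which Theorem \ref{barriers} and Lemma \ref{resonances} a) hold. Constants may now depend on $\omega$.

\begin{proposition}\label{alternative}
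Let $\epsilon\in(0,1)$ and $p\geq1$. For $M$ large and every $\lambda\in[0,\omega]$, at least one of the sets
$$
Z_1=\{|k|\leq M^{1-\epsilon}\},\qquad Z_2=\{M\leq|k|\leq2M\}
$$
has the property that
\begin{equation}\label{alt}
\|u\|_{Z_i}\leq M^{-p}\|u\|+M^{24}\|(K-\lambda)u\|\qquad\text{for all }u\in\Dom K .
\end{equation}
\end{proposition}

\begin{proof}
Theorem \ref{barriers}, at the scales $M^{1-\epsilon}$ and $2M$, provides sites $k_1\in[M^{1-\epsilon},M)$ and $k_2\in[2M,M^2]$ with
$$
\|[V,\one_{(-\infty,k_i]}]u\|\leq M^{-p-21}\|u\|+8M^3\|(K-\lambda)u\| .
$$
By Lemma \ref{negative} and \eqref{comm}, the same estimate holds for $k_0=-\lfloor M\rfloor$. By Lemma \ref{resonances}, one of the intervals $\Lambda=(k_0,k_1]$ and $\Lambda=(k_1,k_2]$ satisfies $\|(K_\Lambda-\lambda)^{-1}\|\leq CM^{20}$. For this interval, the identity
$$
(K_\Lambda-\lambda)\one_\Lambda u=\one_\Lambda(K-\lambda)u+\one_\Lambda[V,\one_\Lambda]u
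$$
gives $\|u\|_\Lambda\leq CM^{-p-1}\|u\|+CM^{23}\|(K-\lambda)u\|$. The first interval contains $Z_1$. The second contains the positive sites of $Z_2$, and Lemma \ref{negative} takes care of the negative ones.
\end{proof}

\subsection{The Floquet modes}

\begin{proposition}\label{modes}
There are $\nu_j$ and $\Phi_j$ satisfying i) of Theorem \ref{main}, and integers $1\leq\kappa_1\leq\kappa_2\leq\dots$, such that $\#\{j:\kappa_j\leq R\}\leq CR^2$ and, for all $\epsilon\in(0,1)$ and $p\geq1$,
\begin{equation}\label{loc}
\|\Phi_j\|_{\{|k|\leq\kappa_j^{1-\epsilon}\}}+\big\||D_t|^p\Phi_j\big\|_{\{|k|\geq\kappa_j^{1+\epsilon}\}}\leq C_{\epsilon,p}\,\kappa_j^{-p}.
\end{equation}
\end{proposition}

\begin{proof}
We first show that the range of $\mathcal E=\one_{[0,\omega)}(K)$ is spanned by eigenvectors. Take $\epsilon=1/2$ and $p=50$, and divide $[0,\omega)$ into $O(M^{50})$ intervals $I$ of length at most $M^{-50}$. By \eqref{alt}, for each $I$ there is $i\in\{1,2\}$ with $\|\one_{Z_i}\one_I(K)\|\leq2M^{-26}$. Grouping the intervals according to $i$, we obtain a partition $[0,\omega)=S_1\cup S_2$ with
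$$
\|\one_{Z_i}\one_{S_i}(K)\|^2\leq\sum_{I\subset S_i}\|\one_{Z_i}\one_I(K)\|^2\leq CM^{-2}.
$$
Hence $\|\one_{Z_2}e^{i\rho K}\mathcal E\one_{Z_1}\|\leq C/M$ for all $\rho\in\R$.

Let $u$ be supported on finitely many sites. Summing over dyadic $M$ shows that $\|e^{i\rho K}\mathcal Eu\|_{\{|k|\geq R\}}\to0$ as $R\to\infty$, uniformly in $\rho$. The orbit $\{e^{i\rho K}\mathcal Eu\}$ is bounded in $\Dom K$, and $\one_{\{|k|\leq R\}}:\Dom K\to\cK$ is compact. So the orbit is precompact, and by Wiener's theorem $\mathcal Eu$ lies in the closed span of the eigenvectors. Such vectors are dense in the range of $\mathcal E$, which therefore has an orthonormal basis $\{\Phi_j\}$ with $K\Phi_j=\nu_j\Phi_j$.

Let $\kappa_j$ be the least positive integer with $\|\Phi_j\|_{\{|k|\leq\kappa_j\}}^2\geq1/2$. We apply Proposition \ref{alternative} with $\lambda=\nu_j$ and $u=\Phi_j$. If $M$ is large and $M^{1-\epsilon}\geq\kappa_j$, then \eqref{alt} fails for $Z_1$, so $\|\Phi_j\|_{Z_2}\leq M^{-p}$. The threshold for $M$ does not depend on $j$, and $\epsilon,p$ are arbitrary. A dyadic summation thus bounds the second term of \eqref{loc}.

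For the first term we may assume that $\kappa_j$ is large. Since $\|\Phi_j\|_{\{|k|\geq\kappa_j\}}^2\geq1/2$, estimate \eqref{alt} fails for $Z_2$ at some scale $M=2^l\kappa_j$, $l\geq0$. It then holds for $Z_1$, which gives the required bound.

If $\kappa_j\leq R$, the equation gives $\|P\Phi_j\|_{\{|k|\leq R\}}\leq CR$. So at least a quarter of $\|\Phi_j\|^2$ is carried by the vectors $e^{-ikt}\varphi_i$ with $|k|\leq R$ and $\lambda_i\leq2CR$. There are $O(R^2)$ such vectors, and Bessel's inequality gives the counting bound. In particular, we can order the modes by increasing $\kappa_j$.

By \eqref{loc}, $\Phi_j\in C^\infty(\T;\cH)$, and the equation then gives $\Phi_j\in C^\infty(\T;\cH^1)$. Since $e^{-ikt}Ke^{ikt}=K+\omega k$, the functions $e^{ikt}\Phi_j$ form an orthonormal basis of $\cK$. Their orthonormality means that $\langle\Phi_i(t),\Phi_j(t)\rangle=\delta_{ij}$ for all $t$.

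For a constant function $g\in\cH$, Parseval's identity in $\cK$ and Bessel's inequality in $\cH$ give $\sum_j|\langle g,\Phi_j(t)\rangle|^2=\|g\|^2$ for almost every $t$. Taking $g=\varphi_1,\varphi_2,\dots$, we see that $\{\Phi_j(t)\}$ is complete for some $t$. It is then complete for all $t$, because the functions $e^{-i\nu_jt}\Phi_j(\omega t)$ solve \eqref{schr}, whose propagator is unitary.
\end{proof}

\subsection{Sobolev estimates}

We recall two classical inequalities for a smooth periodic function $g$, which extend by duality to functions with values in a Hilbert space. If the Fourier coefficients of $g$ vanish for $|k|>a$, then $\sup\|g'\|\leq a\sup\|g\|$ (Bernstein). If they vanish for $|k|<a$, then $\sup\|g\|\leq Ca^{-1}\sup\|g'\|$ (Bohr).

\begin{proof}[Proof of Theorem \ref{main}]
Only ii) remains to be proved. For $R\geq1$ consider the sums
$$
u=\sum_{R\leq\kappa_j<2R}c_j\Phi_j,\qquad\sum|c_j|^2\leq1 .
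$$
Let $\gamma_{r,s}$ be the supremum of $\|D_t^ru(t)\|_{\cH^s}$ over all such $u$ and all $t$. We write $\lesssim$ for an inequality which holds up to a factor $C_\epsilon R^\epsilon$, for every $\epsilon>0$.

By i), $\gamma_{0,0}\leq1$. By Proposition \ref{modes}, the part of $u$ outside $R^{1-\epsilon}\leq|k|\leq(2R)^{1+\epsilon}$ is $O(R^{-\infty})$ in every $C^r(\T;\cH)$. Bernstein's inequality then gives $\gamma_{r,0}\lesssim R^r$.

The function $L_\omega u/\omega$ is a sum of the same type as $u$, and $Pu=L_\omega u-\omega D_tu-Vu$. Thus, for integers $s\geq0$ with $s+1\in\cI$,
$$
\gamma_{r,s+1}\leq C\sum_{r'\leq r+1}\gamma_{r',s}.
$$
By induction, $\gamma_{r,s}\lesssim R^{r+s}$ for all integers $s\geq0$ in $\cI$.

For integers $s\leq0$ with $s-1\in\cI$, the same equation gives $\gamma_{1,s-1}\leq C\gamma_{0,s}$. By Bohr's inequality,
$$
\gamma_{0,s-1}\lesssim R^{-1}\gamma_{0,s}+O(R^{-\infty}).
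$$
We conclude that $\gamma_{0,s}\lesssim R^s$ for all integers $s\in\cI$, and by interpolation for all $s\in\cI$. Summing over dyadic $R$ with the Cauchy-Schwarz inequality, we find
\begin{equation}\label{upper}
\Big\|\sum_jc_j\Phi_j(t)\Big\|_{\cH^s}^2\leq C_{s,\epsilon}\sum_j\kappa_j^{2(s+\epsilon)}|c_j|^2,\qquad s\in\cI,\ \epsilon>0 .
\end{equation}

Apply \eqref{upper} with $s=1$ on the span of $\Phi_1(t),\dots,\Phi_j(t)$, and with $s=-1$ on the closed span of $\{\Phi_i(t)\}_{i\geq j}$. The min-max principle yields
\begin{equation}\label{centres}
C_\epsilon^{-1}\kappa_j^{1-\epsilon}\leq\lambda_j\leq C_\epsilon\kappa_j^{1+\epsilon},\qquad 0<\epsilon<1 .
\end{equation}
So $\kappa_j$ may be replaced by $\lambda_j$ in \eqref{upper}. This is the assertion for $W(t)$. The assertion for $W(t)^*$ follows by duality, since $\cI=-\cI$.
\end{proof}

\section{Global hypoellipticity}\label{sec-GH}

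In this section $V$ is regular.

\begin{definition}
For $\lambda\in\C$, the operator $L_\omega-\lambda$ is \emph{globally hypoelliptic} if every $u\in\F'$ with $(L_\omega-\lambda)u\in\F$ belongs to $\F$.
\end{definition}

\begin{definition}
Let $\omega$ be as in Theorem \ref{main}. A number $\lambda\in\C$ is \emph{not a Liouville number with respect to $\{\nu_j\}$} if there is $p>0$ such that
\begin{equation}\label{liouville}
\inf_{k\in\Z}|\nu_j+\omega k-\lambda|\geq\lambda_j^{-p}\qquad\text{for all large }j .
\end{equation}
\end{definition}

\begin{theorem}\label{GH}
Assume \eqref{hyp}, with $V$ regular.
\begin{enumerate}
\item[a)] For almost every $\omega>0$ and every $\lambda\in\C$, the operator $L_\omega-\lambda$ is globally hypoelliptic if and only if \eqref{liouville} holds.
\item[b)] For each fixed $\lambda\in\C$, and in particular for $\lambda=0$, the operator $L_\omega-\lambda$ is globally hypoelliptic for almost every $\omega>0$.
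\end{enumerate}
\end{theorem}

\begin{proof}
a) By Theorem \ref{expansion} it suffices to consider $\omega D_t+\mathsf N-\lambda$. This operator multiplies $e^{ikt}\varphi_j$ by $\nu_j+\omega k-\lambda$. In this basis, $\F$ consists of the series whose coefficients decay rapidly in $\lambda_j+|k|$, and $\F'$ of those whose coefficients grow at most polynomially.

Under \eqref{liouville}, the multiplier has modulus at least $\lambda_j^{-p}$ for all but finitely many pairs $(j,k)$. This gives global hypoellipticity.

If \eqref{liouville} fails, there are $j_1<j_2<\dots$ and integers $k_l$ with $|\nu_{j_l}+\omega k_l-\lambda|<\lambda_{j_l}^{-l}$. The sequence $\{k_l\}$ is bounded. Then $\sum_le^{ik_lt}\varphi_{j_l}$ lies in $\F'\setminus\F$, while its image lies in $\F$.

b) Condition \eqref{liouville} is clear when $\Im\lambda\neq0$. So let $\lambda\in\R$. Take $\omega$ as in Section \ref{sec-proof}, and such that Lemma \ref{resonances} b) holds. Let $\nu_j'=\nu_j+\omega k_j$ be a point of $\nu_j+\omega\Z$ closest to $\lambda$, and put $\Phi_j'=e^{ik_jt}\Phi_j$. Then $K\Phi_j'=\nu_j'\Phi_j'$, and the sequence $\{k_j\}$ is bounded.

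Let $\Lambda=[1,\kappa_j^2]$. By \eqref{loc} and Lemma \ref{negative}, $\|\Phi_j'\|_{\Z\setminus\Lambda}=O(\kappa_j^{-\infty})$. For large $j$ it follows that
$$
\tfrac12\kappa_j^{-20}\leq\|(K_\Lambda-\lambda)\one_\Lambda\Phi_j'\|\leq|\nu_j'-\lambda|+O(\kappa_j^{-\infty}).
$$
In view of \eqref{centres}, this proves \eqref{liouville}.
\end{proof}

\begin{remark}
Let $a\in C^\infty(\T)$ be positive, with mean $a_0$. Then $\omega D_t+a(t)P+V(t)$ is globally hypoelliptic for almost every $\omega$. Indeed, division by $a$ and the change of variable $t'=a_0^{-1}\int_0^ta$ bring it to the form \eqref{L}, with frequency $\omega/a_0$ and perturbation $V/a$.
\end{remark}

\begin{example}[Harmonic oscillator on $\R$]
Let $V(t,x)$ be real, smooth, and bounded with all its derivatives. For almost every $\omega$, every tempered distribution $u$ on $\T\times\R$ with
$$
\big(\omega D_t-\partial_x^2+x^2+V(t,x)\big)u\in\mathscr S(\T\times\R)
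$$
is a Schwartz function. For $V=0$ we may take $\nu_j\equiv2j-1\pmod\omega$, and \eqref{liouville} becomes the Schwartz class counterpart of the Diophantine condition of \cite{AC}. In that case the conclusion fails for $\omega=1$, so exceptional frequencies do occur.
\end{example}

\end{document}
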